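# Power-law blow-up near the ground state, and blow-up on the boundary, for the two-dimensional cubic Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the focusing cubic Schrödinger equation in two dimensions we construct $H^1$ solutions, with mass arbitrarily close to that of the ground state, which blow up at the rate $(T-t)^{-\nu}$ for any prescribed $\nu>2$. We also construct global solutions whose gradient grows like $t^\mu$ for any prescribed $\mu>0$. This answers the question whether blow-up faster than the pseudo-conformal rate occurs near the ground state. The construction also works in a half-plane with Dirichlet condition, where the finite-time singularity forms on the boundary.

## 1. Introduction

Let $\Omega$ be $\mathbb R^2$ or the half-plane $\{x_2>0\}$, and consider
$$i\partial_tu+\Delta u+|u|^2u=0,\qquad u(t)\in H^1_0(\Omega).\tag{NLS}$$
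Half-plane solutions are the solutions on $\mathbb R^2$ that are odd in $x_2$. The mass $M(u)=\|u\|_2^2$ and the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac14\|u\|_4^4$ are conserved.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, and put $m=\|Q\|_2^2$. Then $\|\nabla Q\|_2^2=m$ and $\|Q\|_4^4=2m$. The sharp Gagliardo–Nirenberg inequality [W1] reads
$$E(v)\ge\frac{m-M(v)}{4M(v)}\|v\|_4^4,\tag{1}$$
so solutions of mass less than $m$ are global.

Mukherjee and Sarkar [MS] study this inequality on compact manifolds with Dirichlet boundary. They show that the Euclidean mass $m$ remains the threshold for the energy to be unbounded below. They also show that concentrating near-optimizers form one bubble, whose scale is much smaller than its distance to the boundary. We address the corresponding dynamical questions in the two local models, the plane and the half-plane: how fast can the flow concentrate this bubble, and can it drive the bubble into the boundary?

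### Previous results

At mass $m$, finite-time blow-up in $\mathbb R^2$ has the pseudo-conformal rate $\|\nabla u\|_2\asymp(T-t)^{-1}$ [Me2]. Slightly above $m$, two rates were known: the log-log rate [MeR] and the pseudo-conformal rate [BW]. Raphaël [Ra] proved that in this mass range blow-up is either log-log or at least as fast as $(T-t)^{-1}$.

Martel and Raphaël [MaR, §1] call the existence of strictly faster blow-up "a long lasting open problem". They describe constructions with a range of rates, available for the critical gKdV equation [MMR], as out of reach for (NLS). Using two or more strongly interacting bubbles, hence mass at least $2m$, they obtained the rate $|\log(T-t)|/(T-t)$, and growth like $\log t$ in infinite time. To my knowledge these were the fastest rates known for (NLS), at any mass. Recent work treats logarithmic concentration on the torus [Ch], lower bounds for the rate [KK], and the limiting mass distribution [Zh].

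On domains, Burq, Gérard and Tzvetkov [BGT] constructed blow-up at interior points. Banica [Ba] proved that boundary blow-up at mass $m$ would have to be faster than $(T-t)^{-1}$, and that it does not occur in a half-plane. I know of no earlier example of blow-up on a Dirichlet boundary for this equation, at any mass.

### New results

**Theorem 1.** Let $\Omega$ be the plane or the half-plane, and let $\nu>2$ and $\delta>0$. There are $T>0$ and a solution $u\in C([0,T),H_0^1(\Omega))$ of (NLS), with $xu(t)\in L^2$ and $\|u\|_2\le\|Q\|_2+\delta$, such that
$$\|\nabla u(t)\|_2=(\sqrt m+o(1))\,(T-t)^{-\nu}\qquad(t\uparrow T).$$
More precisely,
$$\sup_{0\le t<T}\Big\|u(t)-\frac{e^{i\gamma(t)-ix_2/2}}{\ell(t)}\,Q\Big(\frac{x-a(t)}{\ell(t)}\Big)\Big\|_{H^1(\Omega)}\le\delta,$$
where $\gamma(t)\in\mathbb R$, $\ell(t)=(1+o(1))(T-t)^\nu$ and $a(t)=(0,T-t)+o(\ell(t))$.

In the half-plane, the only blow-up point is therefore the boundary point $0$. Together with Banica's theorem, this shows that the infimum of the masses of solutions blowing up on the boundary of a half-plane equals $m$ and is not attained.

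**Theorem 2.** Let $\Omega$ be the plane or the half-plane, and let $\mu>0$ and $\delta>0$. There is a solution $v\in C([0,\infty),H^1_0(\Omega))$ of (NLS) with $\|v\|_2\le\|Q\|_2+\delta$ and
$$\|\nabla v(t)\|_2=(\sqrt m+o(1))\,t^\mu\qquad(t\to\infty).$$

We make no claim about finite-time rates $1<\nu\le2$, about $H^2$ data, or about compact domains, where the waves used below would return to the bubble.

### The mechanism

We reverse time, so that the singularity is at $t=0$. Formally, the scale $r$ of a bubble of mass $m-D$ obeys $\ddot r=cD/r^3$. Thus $r=t^\nu$ requires a mass deficit $D\asymp b^2$, where $b=t^{2\nu-1}$.

We impose this deficit by infinitely many collisions. In each, three fast wave packets cross the bubble simultaneously. Their frequencies form a resonant rectangle with the frequency zero, so they exchange with the bubble a mass that is *cubic* in their size $\eta$. Hence $\eta\approx b^{2/3}$ suffices. Their other effects on the bubble have size $\eta^2\ll b$ and are harmless. Their $H^1$ norms are about $\eta/t^\nu=t^{(\nu-2)/3}$, which is summable when $\nu>2$.

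Brouwer's theorem synchronizes the packets with the phase of the bubble. The bubble itself is controlled by (1), its stability, and virial identities. No numerically verified spectral property is used.

Several ingredients come from earlier work: resonant rectangles and multiphase geometric optics [CKSTT, CDS], compactness from the singular time [Me1], radiation that is flat at the singular point [BW], the application of (1) after multiplying by a phase [Ba], and energy–virial monotonicity [RS]. For the local theory, Strichartz estimates and symmetries, see [Ca].

## 2. Notation and two standard lemmas

Write $f(z)=|z|^2z$, $f'(P)Z=2|P|^2Z+P^2\bar Z$, $(v,w)=\operatorname{Re}\int v\bar w$ and $\langle s\rangle=(1+|s|^2)^{1/2}$. Let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$.

Fix $\nu>1$. For small $t>0$ put
$$\lambda=t^\nu,\qquad b=\lambda^2/t,\qquad X=(0,t),\qquad \|v\|_t=\|v\|_2+\lambda\|\nabla v\|_2,$$
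$$\kappa=\|xQ\|_2^2,\qquad D_*=\frac\kappa4\nu(\nu-1)b^2,\qquad E_*=\frac\kappa8\dot\lambda^2+\frac{D_*}{2\lambda^2}\asymp \frac bt .$$
Note that $b/\lambda=\lambda/t\to0$ and $b^2/\lambda^2=b/t$.

Fix $p\ge1000$ with $p(\nu-1)\ge10$, and also with $p(\nu-2)\ge100$ if $\nu>2$. For large integers $k$ set
$$t_k=k^{-p},\quad \lambda_k=\lambda(t_k),\quad b_k=b(t_k),\quad N_k=k^{10},\quad h_k=k^{-8},$$
$$d_k=D_*(t_k)-D_*(t_{k+1})\asymp b_k^2/k,\qquad \eta_k=(N_kd_k/4)^{1/3}\asymp k^3b_k^{2/3}.$$
Then
$$\sum_{t_k\le2t}N_k\eta_k\lesssim t^{-14/p}b^{2/3}\le b^{5/8}.\tag{2}$$

We work on $[\tau,T]=[t_{n+1},t_{k_0-1}]$, with collisions indexed by $k_0\le k\le n$. The integer $k_0$ is large, and eventually $n\to\infty$. Collision $k$ occupies the *window* $I_k=[t_k^-,t_k^+]$, where $t_k^\pm=t_k\pm h_k\lambda_k^2$. The windows are disjoint. *Frame $k$* is the following symmetry of the equation:
$$v(t,x)=\lambda_k^{-1}e^{i(x_2/2-t/4)}v^\sharp(s,y),\qquad s=\frac{t-t_k}{\lambda_k^2},\quad y=\frac{x-X(t)}{\lambda_k}.$$
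When working in this frame we often drop $\sharp$ and the index $k$.

All implied constants, and all $o(\cdot)$ as $t\to0$, are uniform in $k_0$, $n$ and the parameters $\zeta_k$ introduced below. Time integrals are restricted to the interval under consideration. We write $F=\bar o(t^\sigma)$ if $t^{-1}\int_{t/2}^t|F|=o(t^\sigma)$. Dyadic summation gives
$$F=\bar o(t^{\sigma-1}),\ \ \sigma>0\quad\Longrightarrow\quad\int_\tau^t|F|=o(t^\sigma).\tag{3}$$
An error is *negligible* if it is $O(t^{100\nu})$ in $H^1$. For $t\asymp t_k$, an error $O(k^{-q})$ in frame $k$ is negligible when $q$ is large enough.

**Lemma 3 (stability).** If $v\in H^1(\mathbb R^2)$, $\|v\|_4^4=2m$, and $2E(v)+M(v)-m$ is small, then for some $\gamma,a$,
$$\|v-e^{i\gamma}Q(\cdot-a)\|_{H^1}^2\lesssim2E(v)+M(v)-m .$$

*Proof.* The right side equals $\|v\|_{H^1}^2-2m$. By (1) and its equality cases, it is nonnegative and vanishes only on the orbit of $Q$. Concentration-compactness [Li] shows that $v$ is close to this orbit. After a translation and a phase rotation, $v=Q+z$ with $z$ small and $(z,iQ)=(z,\partial_jQ)=0$. The constraint gives $(z,Q^3)=O(\|z\|_{H^1}^2)$. Moreover,
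$$2E(v)+M(v)-m=(L_+\operatorname{Re}z,\operatorname{Re}z)+(L_-\operatorname{Im}z,\operatorname{Im}z)+O(\|z\|_{H^1}^3),$$
where $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$.

By [W2, Kw], $L_-\ge0$ has kernel spanned by $Q$, while $L_+$ has exactly one negative eigenvalue and kernel spanned by the $\partial_jQ$. Since $L_+Q=-2Q^3$, the form $L_+$ is coercive on $\{Q^3,\partial_1Q,\partial_2Q\}^\perp$. The claim follows. ∎

Fix a radial function $\psi\ge0$ with $\psi(0)>0$ and $\hat\psi\in C_c^\infty$. It will be normalized in Section 3.

**Lemma 4 (small packets).** Let $\eta>0$ be small.

(i) Suppose $A$ solves (NLS) on $\mathbb R^2$, and $A(s_0)/\eta$ lies in a fixed bounded subset of the Schwartz space $\mathcal S$ for some $|s_0|\le1$. Then $A$ is global and, for all $l,q$,
$$|\nabla^lA(s,y)|\lesssim_{l,q}\eta\,\langle s\rangle^{-1}\big\langle y/\langle s\rangle\big\rangle^{-q}.\tag{4}$$

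(ii) For $|c|\le1$ and $0<b_0<1/2$ there is such a solution, depending continuously on $c$, with
$$A(s)=\eta\big(c\psi+O_{\mathcal S}(|s|+b_0+\eta^2)\big)\qquad(|s|\le1).$$
For $-1/b_0\le s\le-1$ and $|y|\ge C_\psi|s|$, it satisfies (4) with the additional factor $(|s|^{-1}-b_0)^q$.

*Proof.* On time intervals of length at most $2$, the usual energy estimates for $y^\alpha\partial^\beta A$ apply. They show that data of size $O(\eta)$ in $\mathcal S$ give a solution of size $O(\eta)$ in $\mathcal S$, which differs from the free solution by $O(\eta^3)$. The pseudo-conformal symmetry
$$A(s,y)=s^{-1}e^{i|y|^2/4s}\tilde A(-1/s,\,y/s)$$
reduces each of the ranges $s\ge1$ and $s\le-1$ to such an interval. This proves (i).

Under this symmetry, the free solution $e^{is\Delta}\psi$ corresponds to the free solution with value $\psi_0(z)=(4\pi i)^{-1}\hat\psi(z/2)$ at time $0$. For (ii), take the nonlinear solution with $\tilde A(b_0)=\eta c\psi_0$. Comparison with the free flow gives the expansion. By the equation, every time derivative of $\tilde A$ at time $b_0$ is supported in $\operatorname{supp}\psi_0$. Taylor's formula gives the additional factor. ∎

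## 3. The beams

### Construction

Work in frame $k$. Let $\omega_1,\omega_2,\omega_3$ be the vectors $(2,1)$, $(-1,2)$, $(1,3)$ rotated by the angle $1/k$. Put
$$\Phi_j=N\omega_j\cdot y-N^2|\omega_j|^2s,\qquad \Gamma_k(y)=\int_{\mathbb R}\prod_{j=1}^3\psi(y-2\sigma\omega_j)\,d\sigma .$$
Since $\omega_1\perp\omega_2$ and $\omega_3=\omega_1+\omega_2$, we have $\Phi_1+\Phi_2-\Phi_3=0$. Normalize $\psi$ so that $\int\Gamma_kQ=2$. By rotation invariance this condition does not depend on $k$.

Let $\zeta_k\in\mathbb C$ be a parameter with $|\zeta_k|\le1$, and put $c_1=i\zeta_k$ and $c_2=c_3=1$. The three *beams of generation $k$* are
$$B_j=e^{i\Phi_j}\chi\Big(\frac{y-2N\omega_js}{k\langle s\rangle}\Big)\alpha_j+e^{-i\Phi_j}\chi\Big(\frac yk\Big)\chi\Big(\frac{Ns}k\Big)\beta_j .\tag{5}$$
The second term is supported in $|s|\le2k/N<h$. The amplitudes are defined in three stages.

*Before the collision* ($s\le-h$). Let $A_j$ be given by Lemma 4(ii) with $(\eta,c,b_0)=(\eta_k,c_j,b_k)$. Put $\alpha_j(s,y)=A_j(s,y-2N\omega_js)$.

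*During the collision* ($|s|\le h$). Suppose we are given a truncated standing wave
$$P(s,y)=\chi(y/k)\,e^{i\gamma_0+is/\ell_0^2}\,\ell_0^{-1}Q\big((y-y_0)/\ell_0\big),\qquad \tfrac12\le\ell_0\le2,\quad|y_0|\le1.\tag{6}$$
Its parameters will be read from the solution at time $t_k^-$. It solves (NLS) up to a negligible error.

Let $\mathcal L=i\partial_s+\Delta+2|P|^2$. Dropping $j$, we want to solve
$$\mathcal L(e^{i\Phi}\alpha)+P^2e^{i\Phi}\bar\beta=0,\qquad \mathcal L(e^{-i\Phi}\beta)+P^2e^{-i\Phi}\bar\alpha=0.\tag{7}$$
Put $\alpha^0(s,y)=A(-h,y-2N\omega s)$ and $\mathcal IF(s,y)=\int_{-h}^sF(s',y-2N\omega(s-s'))\,ds'$. System (7) follows from $(\alpha,\beta)=(\alpha^0,0)+\mathcal K(\alpha,\beta)$, where
$$\mathcal K(\alpha,\beta)=\Big(i\,\mathcal I\big(\Delta\alpha+2|P|^2\alpha+P^2\bar\beta\big),\ \frac{(\mathcal L-2iN\omega\cdot\nabla)\beta+P^2\bar\alpha}{2N^2|\omega|^2}\Big).$$

Let $\mathcal A$ be the class of functions all of whose derivatives in $N^{-1}\partial_s$ and $\partial_y$ are $O(\langle y-2N\omega s\rangle^{-q})$ for every $q$, uniformly in $k$. Define $\mathcal A_0\subset\mathcal A$ in the same way with the weight $\langle y\rangle^{-q}\langle Ns\rangle^{-q}$. Then $P^2\mathcal A\subset\mathcal A_0$. Also $\mathcal I\mathcal A\subset h\mathcal A$, because $N^{-1}\le h$ and $N^{-1}\partial_s\mathcal IF=N^{-1}F-2\omega\cdot\nabla\mathcal IF$. Hence $\mathcal K$ maps $\mathcal A\times\mathcal A_0$ into $h(\mathcal A\times\mathcal A_0)$.

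Define $(\alpha,\beta)=\sum_{l<L}\mathcal K^l(\alpha^0,0)$, where $L$ is a large fixed integer. The error in (7) lies in $\eta N^2h^L\mathcal A$ and is negligible. The amplitude $\alpha$ is continuous at $s=-h$, and
$$\alpha_j-\eta c_j\psi(y-2N\omega_js)\in h\eta\,\mathcal A,\qquad \beta_j\in h\eta\,\mathcal A_0.\tag{8}$$

Let $Z^+$ and $Z^-$ be the sums over $j$ of the first and second terms in (5). The cutoffs cause errors $O(k^{-q})$ for every $q$. Therefore
$$\mathcal LZ^\pm+P^2\overline{Z^\mp}\ \text{ is negligible on }I_k,\qquad Z^-(-h)=Z^-(h)=0.\tag{9}$$

*After the collision* ($s\ge h$). Put $\alpha_j(s,y)=A_j^{\rm out}(s,y-2N\omega_js)$, where $A_j^{\rm out}$ is the solution of (NLS) that makes $\alpha_j$ continuous at $s=h$. Lemma 4(i) applies to it.

In the half-plane case we also count the mirror images $-B(t,x_1,-x_2)$ as beams. Let $Z$ be the sum of all beams of generations $k_0,\dots,n$, in the original variables. It satisfies the boundary condition, and it is continuous and piecewise smooth in time. Its value at $t=\tau$ depends only on $\zeta=(\zeta_k)$.

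### Estimates

Call the three beams (5) *active* when $t$ is in the interior of $I_k$, and call all other beams *inactive*. Active beams lie within distance $Ck^2\lambda_k\ll t$ of $X$, so their mirror images vanish on $\Omega$. Call a beam of generation $k$ *waiting* if $t\le t_k/2$.

Put $\|B\|_*=\|B\|_\infty+\lambda\|\nabla B\|_\infty$. Let $g(t)$ be the sum of $\|B\|_*$ over all beams, and let $g_1(t)$ be the sum over the beams that are not waiting.

**Lemma 5.**

(a) The sum of $(i\partial_t+\Delta)B+f(B)$ over the inactive beams is negligible on $\Omega$.

(b) Inactive beams are supported at distance $\gtrsim t^{-2/p}\lambda$ from $X$.

(c) The support of a waiting beam meets that of no other beam.

(d) A beam of generation $k$ satisfies $\|B\|_2\lesssim\eta_k$ and $\|\nabla B\|_2\lesssim N_k\eta_k/\lambda_k$. Moreover,
$$g\le g_1+C,\qquad \lambda g_1\lesssim b^{5/8},\qquad\int_{t/2}^tg_1^2\lesssim b^{5/4}.$$

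*Proof.* (a) By Galilean invariance, only the cutoff in (5) causes an error. By (4), this error is $O(k^{-q})$ in $H^1$ for every $q$. That suffices for the sum over $t_k\le2t$. If $t\le t_k/2$, then
$$0\le|s|^{-1}-b_k=\frac{\lambda_k^2\,t}{t_k(t_k-t)}\le2t,$$
so Lemma 4(ii) improves the error to $O(t^qk^{-q})$.

(b) The support of (5) lies in $|y-2N\omega_js|\le20k\langle s\rangle$. On it,
$$x-X=\frac{2N_k(t-t_k)}{\lambda_k}\,(\omega_j+e),\tag{10}$$
where $e=O(k^{-1})$ for $|s|\ge h$, and $e=O(k^{-9})$ for $|s|\ge1$.

For an inactive beam (5), this gives $|x-X|\gtrsim k^2\lambda_k$ if $t\in[t_k/2,2t_k]$, and $|x-X|\gtrsim N_k$ otherwise. Since the $\omega_j$ stay away from the vertical direction, every beam (5) is also at distance $\gtrsim t$ from $(0,-t)$. This handles the mirror images.

(c) Let $x$ be in the support of a waiting beam of generation $k$. Then $|x|\gtrsim N_k$, and $x$ makes an angle $O(k^{-9})$ with that beam's line, which is $\mathbb R\omega_j$ or its mirror image.

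Suppose $x$ also lies in the support of a beam of generation $k'$. Then $|s|\ge1$ in frame $k'$, because $N_{k'}\lambda_{k'}\ll1$. By (10), $x$ makes an angle $O(k'^{-9}+k^{-10})$ with the second beam's line. But the lines of distinct beams make an angle $\gtrsim\min(k,k')^{-2}$, a contradiction.

(d) The $L^2$ bounds follow from (4) and (8), as does
$$\|B\|_*\lesssim N_k\eta_k\,\frac{\lambda_k+\lambda}{\lambda_k^2+|t-t_k|}.$$
Waiting beams contribute at most $C\sum N_k\eta_k\lambda_k/t_k\lesssim1$. For $t_k\le2t$, the fraction is $O(1/\lambda)$, and its norm in $L^2(t/2,t)$ is $O(1)$. Now use (2). ∎

## 4. The effect of the beams on the bubble

Let $u$ be a Schwartz solution of (NLS), and put $U=u-Z$. Then
$$i\partial_tU+\Delta U+f(U)=-R,\qquad R=(i\partial_t+\Delta)Z+f(U+Z)-f(U).$$
The mass deficit $D=m-M(U)$ satisfies
$$\dot D=2\operatorname{Im}\int R\bar U.\tag{11}$$

Let $Z^a$ be the sum of the active beams, which is zero outside the windows. By (9) and Lemma 5(a), $R=R_1+R_2+R_3$ up to a negligible error, where
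$$\begin{aligned}
R_1&=\big(f'(U)-f'(P)\big)Z^a+f'(Z^a)U+f(Z^a),\\
R_2&=f(U+Z)-f(U+Z^a)-f(Z)+f(Z^a),\\
R_3&=f(Z)-f(Z^a)-\textstyle\sum_{B\text{ inactive}}f(B).
\end{aligned}$$
Every monomial in $R_2$ contains $U$ and an inactive beam. Every monomial in $R_3$ contains an inactive beam and a different beam, so by Lemma 5(c) no waiting beam occurs in $R_3$. Placing an undifferentiated factor in $L^2$ and using (2), we get
$$\|R_3\|_t\lesssim b^{5/8}g_1^2.\tag{12}$$

We need one Strichartz bound. Suppose $\|U\|_t\lesssim1$ on a time interval of length at most $\lambda^2$, and rescale by $\lambda$. By Lemma 5, $Z$ is then bounded in $W^{1,\infty}$, and $(i\partial_s+\Delta)Z+f(Z)$ is bounded in $H^1$. By Sobolev embedding, $f(U+Z)-f(Z)$ is bounded in $W^{1,4/3}+H^1$. Hence
$$\|U\|_{L^4_sW^{1,4}_y}\lesssim1\quad\text{in the rescaled variables.}\tag{13}$$

Fix a smooth convex function $\vartheta$, constant on $(-\infty,\frac14]$, with $\vartheta(\sigma)=\frac\sigma2-\frac14$ for $\sigma\ge\frac12$. Put
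$$\Theta=t\,\vartheta(x_2/t),\qquad W=e^{-i\Theta}U.$$
Thus $\nabla\Theta$ is bounded, and $\Theta$ is the Galilean phase $x_2/2-t/4$ for $x_2\ge t/2$. Consider the condition
$$W=S+w,\qquad S=\frac{e^{i\gamma}}\ell Q\Big(\frac{x-a}\ell\Big),\qquad \ell\asymp\lambda,\quad|a-X|\lesssim\lambda,\quad\|w\|_t\lesssim b.\tag{C}$$

**Proposition 6 (one collision).** Suppose (C) holds at $t_k^-$, with $\ell/\lambda_k\in[\frac12,2]$ and $|a-X|\le\lambda_k$. Choose the parameters in (6) so that $P(-h)$ is the truncation of $\lambda_kS(X+\lambda_ky)$. Then $u$ extends through $I_k$, and (C) holds on $I_k$ with $\ell$ and $a-X$ constant. Moreover,
$$\int_{I_k}\|R_1\|_t\,dt\lesssim N_k\eta_kb_k^{5/8},\tag{14}$$
$$2\int_{I_k}\operatorname{Im}\int R_1\bar U\,dx\,dt=d_k\Big(\operatorname{Re}\Big[\zeta_k\int\Gamma_k\,\overline{P(-h)}\,dy\Big]+O(k^{-6})\Big).\tag{15}$$

*Proof.* Work in frame $k$ and put $\varepsilon=U-P$, so that $\|\varepsilon(-h)\|_{H^1}\lesssim b$.

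*Persistence.* As long as $\|\varepsilon\|_{H^1}\le1$, (13) gives $\int\|\varepsilon\|_\infty^2\,ds\lesssim1$. In $L^2\cap L^\infty$ we have $Z^a=O(\eta)$ and $\nabla Z^a=O(N\eta)$. Therefore
$$\|R_1\|_{H^1}\lesssim N\eta\,(1+\|\varepsilon\|_\infty)\|\varepsilon\|_{H^1}+N\eta^2 .\tag{16}$$
By Lemma 5(b), $P$ vanishes on the inactive beams. Thus $\|R_2\|_{H^1}\lesssim(1+\|\varepsilon\|_\infty)\|\varepsilon\|_{H^1}$, while (12) gives $\|R_3\|_{H^1}\lesssim b^{15/8}$. It follows that
$$\|(i\partial_s+\Delta)\varepsilon\|_{H^1}\lesssim(1+\|\varepsilon\|_\infty^2)\|\varepsilon\|_{H^1}+b^{5/4}.$$

We apply Duhamel's formula after undoing the Galilean boost, so that the boundary is fixed. This changes the norms by bounded factors. Gronwall's inequality gives $\|\varepsilon\|_{H^1}\lesssim b$. This proves the extension and (C). Estimate (14) then follows from (16), since $b\le\eta\lesssim b^{5/8}$.

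*Mass transfer.* Expand $R_1\bar U$ with $U=P+\varepsilon$. The terms $2|Z^a|^2|U|^2$ and $2|P|^2(\bar\varepsilon Z^a+\varepsilon\overline{Z^a})$ are real. Since $\eta b^2+\eta^2b\lesssim h\eta^3$, we obtain
$$\operatorname{Im}\int R_1\bar U=2\operatorname{Im}\int\bar P^2\varepsilon Z^a+\operatorname{Im}\int\bar P^2(Z^a)^2+\operatorname{Im}\int f(Z^a)\bar P+O(h\eta^3).\tag{17}$$

The first two terms are time derivatives up to acceptable errors. Indeed, $R_2$ and $R_3$ vanish on the support of $Z^-$, and $\|R_1\|_2\lesssim\eta^2$. So $\mathcal L\varepsilon+P^2\bar\varepsilon=O(\eta^2)$ in $L^2$ on that support. Using (9) and $\|Z^-\|_2\lesssim h\eta$, we find
$$\frac d{ds}(\varepsilon,Z^-)=\operatorname{Im}\int\bar P^2\varepsilon\,(Z^++Z^-)+O(h\eta^3),$$
$$\frac d{ds}\|Z^-\|_2^2=2\operatorname{Im}\int\bar P^2Z^+Z^-+O(h\eta^3).$$
The integrals $\int\bar P^2(Z^\pm)^2$ are $O(N^{-q})$ for every $q$, by nonstationary phase, since $\omega_j+\omega_{j'}\neq0$. Because $Z^-(\pm h)=0$, the first two terms in (17) have time integral $O(h^2\eta^3)$.

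The third term contains the frequencies $N(\pm\omega_j\pm\omega_{j'}\pm\omega_{j''})$. Only the combinations $\pm(\omega_1+\omega_2-\omega_3)$ vanish, and the others contribute $O(N^{-q})$. Terms containing a factor $\beta_j$ are $O(h\eta^3)$. The remaining term of $f(Z^a)$ is $2\alpha_1\alpha_2\bar\alpha_3$. By (8) and $P(s)=P(-h)+O(h)$,
$$\operatorname{Im}\int f(Z^a)\bar P=2\eta^3\operatorname{Re}\Big[\zeta_k\int\prod_j\psi(y-2N\omega_js)\,\overline{P(-h)}\,dy\Big]+O(h\eta^3).$$
Integrate over $|s|\le h$ and substitute $\sigma=Ns$, which ranges over $[-k^2,k^2]$. Since $4\eta^3/N=d_k$ and $h^2\eta^3\lesssim k^{-6}d_k$, this gives (15). ∎

**Lemma 7.** Suppose (C) holds on an interval starting at $\tau$, and each window in it is as in Proposition 6. Then
$$\|R\|_t=\bar o(b/t),\qquad \int(R-R_1)\bar U\,dx=\bar o(b^2/t).$$

*Proof.* In rescaled variables, $\|w\|_\infty\lesssim\|w\|_{H^1}^{3/4}\|w\|_{W^{1,4}}^{1/4}$. By (13), the scale-invariant integral $\int\|w\|_\infty^2\,dt$ is $O(b^{3/2})$ on each interval of length $\lambda^2$. Summing over $O(1/b)$ such intervals gives $\int_{t/2}^t\|w\|_\infty^2\lesssim b^{1/2}$.

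By Lemma 5(b) and the exponential decay of $Q$, the terms of $R_2$ containing $S$ are negligible. Hence
$$\int_{t/2}^t\|R_2\|_t\lesssim b\int_{t/2}^t\big(1+g^2+\|w\|_\infty^2\big)\lesssim b\,(t+b^{1/2}).$$
The corresponding integral for $R_3$ is $O(b^{15/8})$, by (12). For $R_1$ it is $O(b^{5/4})$, by (14) and (2). This proves the first claim. The second follows because $U=O(b)$ in $L^2$ on the supports of $R_2$ and $R_3$. ∎

## 5. Energy and moments of the bubble

Put $\theta=(\nu-1)/(4\nu)$. Choose a smooth nonincreasing function $\upsilon$, equal to $1$ on some interval $[0,c_0]$ and to $0$ on $[\frac14,\infty)$, with $\sigma\upsilon'(\sigma)\ge-\theta$. Define
$$\phi(t,x)=t^2\int_0^{|x-X|/t}2\sigma\,\upsilon(\sigma)\,d\sigma .$$
Then $\phi=|x-X|^2$ for $|x-X|\le c_0t$. Everywhere, $\phi\asymp\min(|x-X|^2,t^2)$ and $-2\theta\le\nabla^2\phi\le2$. Put
$$E=E(W),\qquad V=\int\phi|W|^2,\qquad J=\tfrac12\operatorname{Im}\int\bar W\,\nabla\phi\cdot\nabla W,$$
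$$\Xi=\tfrac12\int\nabla\phi\,|W|^2,\qquad \Pi=\tfrac12\operatorname{Im}\int\bar W\,\nabla^2\phi\,\nabla W,\qquad K=\tfrac12\int_{|x-X|\ge c_0t}|\nabla W|^2 .$$

Under (C), in the region $|x-X|\ge c_0t/2$ we have
$$\|W\|_2\lesssim b,\qquad\|\nabla W\|_2\lesssim b/\lambda,\qquad\|W\|_4^4\lesssim b^4/\lambda^2.\tag{18}$$
Inserting (C) in the definitions also gives
$$\Xi=m(a-X)+o(\lambda),\qquad V=\kappa\ell^2+m|a-X|^2+o(\lambda^2),\qquad J=O(b).\tag{19}$$

**Lemma 8.** Under the hypotheses of Lemma 7, there is a function $H$ with $0\le H\le4(1+\theta)K$ such that
$$\dot E\le\frac{\dot D}{2\ell^2}+\bar o(b/t^2),\tag{20}$$
$$\dot V=4J+\bar o(b),\qquad\dot J=4E-H+\bar o(b/t),\tag{21}$$
$$\dot\Xi=2\Pi+\bar o(\lambda/t),\qquad\dot\Pi=\bar o(\lambda/t^2).\tag{22}$$

*Proof.* With $\tilde R=e^{-i\Theta}R$ and $\Psi=\partial_t\Theta+|\nabla\Theta|^2$, we have
$$\partial_tW=i(\Delta W+f(W))-(2\nabla\Theta\cdot\nabla+\Delta\Theta)W-i\Psi W+i\tilde R.$$
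For $x_2\ge t/2$, $\Psi=0$ and $2\nabla\Theta=(0,1)$. For $x_2\le t/4$, $\nabla\Theta=0$ and $\Psi$ is constant. In particular, no boundary terms occur below.

Writing $E'(W)=-\Delta W-f(W)$, we compute
$$\begin{aligned}\dot E={}&-2\int\partial_2^2\Theta\,|\partial_2W|^2+\tfrac12\int\big(\Delta^2\Theta\,|W|^2+\Delta\Theta\,|W|^4\big)\\&-\operatorname{Im}\int\bar W\,\nabla\Psi\cdot\nabla W+(E'(W),i\tilde R).\end{aligned}$$
The first term is nonpositive by convexity. By (18), the next two terms are $O(t^{-3}b^2+t^{-1}b^4\lambda^{-2}+t^{-1}b^2\lambda^{-1})$, which is $o(b/t^2)$.

Since $E'(S)+\ell^{-2}S=0$, condition (C) and (11) give
$$(E'(W),i\tilde R)=-\ell^{-2}(W,i\tilde R)+O(\lambda^{-2}b\|R\|_t)=\frac{\dot D}{2\ell^2}+O(t^{-1}\|R\|_t).$$
Lemma 7 now yields (20).

Next let $\varpi$ be $\phi$ or $\frac12\partial_j\phi$, and put $\varpi'=(\partial_t+\partial_2)\varpi$. The function $\varpi'$ vanishes for $|x-X|\le c_0t$, and $\nabla\varpi$ is supported in $x_2\ge3t/4$. The virial identities are
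$$\frac d{dt}\int\varpi|W|^2=2\operatorname{Im}\int\bar W\,\nabla\varpi\cdot\nabla W+\int\varpi'|W|^2+2(\varpi W,i\tilde R),$$
$$\begin{aligned}\frac d{dt}\operatorname{Im}\int\bar W\,\nabla\varpi\cdot\nabla W={}&2\int\nabla^2\varpi(\nabla W,\nabla\bar W)-\tfrac12\int\big(\Delta\varpi|W|^4+\Delta^2\varpi|W|^2\big)\\&+\operatorname{Im}\int\bar W\,\nabla\varpi'\cdot\nabla W-(2\nabla\varpi\cdot\nabla W+\Delta\varpi\,W,\tilde R).\end{aligned}$$

Put $H=\int(2\,\mathrm{Id}-\nabla^2\phi)(\nabla W,\nabla\bar W)$, which has the stated bounds. By (C) and (18),
$$\begin{aligned}
|\dot V-4J|&\lesssim tb^2+\lambda^2\|R\|_2,\\
|\dot J-4E+H|&\lesssim b^4/\lambda^2+b^2/t^2+b^2/\lambda+\|R\|_2,\\
|\dot\Xi-2\Pi|&\lesssim b^2+\lambda\|R\|_2,\\
|\dot\Pi|&\lesssim b/t^2+\|R\|_2/\lambda .
\end{aligned}$$
Lemma 7 gives (21) and (22). ∎

**Lemma 9.** If (C) holds and $0\le D\lesssim b^2$, then
$$K\le E-\frac{J^2}{2V}-\frac D{2\ell^2}+o(b/t).\tag{23}$$

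*Proof.* Take a smooth partition $\chi_1^2+\chi_2^2=1$ at scale $t$, with $\chi_1=1$ for $|x-X|\le c_0t/2$ and $\chi_1=0$ for $|x-X|\ge c_0t$. Put $W_1=\chi_1W$. By (18),
$$E\ge E(W_1)+K-o(b/t).$$
Let $V_1,J_1$ be the moments of $W_1$. Again by (18), $V_1=V+o(\lambda^2)$ and $J_1=J+o(b)$. Also $M(W_1)\le m-D$ and $\|W_1\|_4^4=(2m+o(1))\ell^{-2}$.

Apply (1) to $W_1\exp\big(-iJ_1|x-X|^2/(2V_1)\big)$. This gives
$$E(W_1)-\frac{J_1^2}{2V_1}\ge\frac D{4m}\|W_1\|_4^4=\frac D{2\ell^2}+o(b/t).$$
Combining the two inequalities proves (23). ∎

## 6. Choice of the phases and uniform estimates

Let $u_\zeta$ be the maximal solution of (NLS) with $u_\zeta(\tau)=e^{i\Theta}W(\tau)+Z(\tau)$, where, at $t=\tau$,
$$W=c\,\chi\Big(\frac{8(x-X)}t\Big)\,e^{i\nu|x-X|^2/4t}\,\frac1\lambda Q\Big(\frac{x-X}\lambda\Big).\tag{24}$$
The constant $c>0$ is chosen so that $D(\tau)=D_*(\tau)$. The data are smooth, compactly supported, and continuous in $\zeta$ with values in $H^1$.

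### The phases

For $k_0\le k\le n$, let $\mathsf n_k(\zeta)=\sup_{[\tau,t_k^-]}\|u_\zeta\|_{H^1}$, with value $\infty$ if $u_\zeta$ does not exist on this whole interval. When $\mathsf n_k(\zeta)<\infty$, define in frame $k$
$$\Lambda_k(\zeta)=\int\chi(y/k)\,\Gamma_k(y)\,u^\sharp_\zeta(-h_k,y)\,dy,$$
$$F_k(\zeta)=\chi\big(\tau^{2\nu}\mathsf n_k(\zeta)\big)\,\frac{\Lambda_k(\zeta)}{\max(1,|\Lambda_k(\zeta)|^2)}.$$
Otherwise put $F_k(\zeta)=0$.

By continuous dependence, $F_k$ is continuous where $\mathsf n_k<\infty$. By continuous dependence and the blow-up alternative, it vanishes near every point where $\mathsf n_k=\infty$. So $(F_k)$ is a continuous map of the closed unit polydisc into itself. Brouwer's theorem gives a fixed point $\zeta$. Fix it, and write $u_n=u_\zeta$.

**Proposition 10.** If $k_0$ is large, then for every $n\ge k_0$ the solution $u_n$ exists on $[\tau,T]$. With the profiles (6) chosen successively as in Proposition 6, it satisfies (C) there, and
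$$\ell=(1+o(1))\lambda,\qquad a=X+o(\lambda).$$

*Proof.* Call a time *regular* if it is not in the interior of a window. At regular times define $\ell$ by $\|W\|_4^4=2m/\ell^2$. Put
$$r=\sqrt{V/\kappa},\qquad\rho=\frac{2J}{\kappa r},\qquad G=E-\frac{J^2+\kappa D}{2V}=E-\frac\kappa8\rho^2-\frac D{2r^2}.$$
For a small fixed $\delta_0>0$, our bootstrap hypothesis at regular times is
$$E\le2E_*,\qquad\Big|\frac D{D_*}-1\Big|+\Big|\frac\ell\lambda-1\Big|+\Big|\frac r\lambda-1\Big|+\Big|\frac\rho{\dot\lambda}-1\Big|+\frac{|\Xi|}\lambda\le\delta_0.\tag{B}$$

In (24), $c^2=1-D_*/m$ and $E=c^2E_*$, up to exponentially small errors. Direct computation shows that at $t=\tau$ the sum in (B) is $o(1)$, that $G=o(b/t)$, and that $\Xi=\Pi=0$.

Assume (B) holds up to a regular time $t^*$. If $t^*$ is the left endpoint of a window, we include that window in the argument below. We shall show that, at all regular times considered, $E=(1+o(1))E_*$ and the sum in (B) is $o(1)$. For large $k_0$, continuity and the blow-up alternative then finish the proof.

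*Step 1: closeness to a soliton.* At regular times, $2\ell^2E-D\lesssim b^2$. Apply Lemma 3 to $\ell W(\ell\,\cdot)$, with $W$ extended by zero. It gives $W=S+w$ with $\|w\|_t\lesssim b$. Since $V\lesssim\lambda^2\ll t^2$, we must have $|a-X|\lesssim\lambda$. Thus (C) holds, and (19) improves the last bound to $|a-X|\lesssim(\delta_0+o(1))\lambda$.

Proposition 6 therefore applies to each window. We obtain (C) afresh from (B) at each left endpoint, so its constants do not accumulate. Lemmas 7 and 8 now apply on the whole interval.

*Step 2: the mass deficit.* Fix a window $I_k$ under consideration. By (C) and Lemma 5(d), $\mathsf n_k\lesssim\tau^{-\nu}$, so the cutoff in $F_k$ equals $1$. By Lemma 5(b), no beam meets $|y|\le2k$ at time $t_k^-$. Hence
$$\Lambda_k=\int\Gamma_kP(-h)\,dy+O(b).$$
Since $\int\Gamma_kQ=2$, we have $|\Lambda_k|\ge1$ if $\delta_0$ is small. The fixed-point equation becomes $\zeta_k\bar\Lambda_k=1$, and the right side of (15) is $d_k(1+o(1))$.

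The $d_k$ telescope, and $t_{k+1}/t_k\to1$. By (11), Lemma 7 and (3),
$$D=(1+o(1))D_*\quad\text{at regular times}.\tag{25}$$

*Step 3: interpolation across the windows.* Inside a window, (C) gives only $D=O(b)$ and $E=O(1/t)$. From now on, replace $D$ and $E$ inside each window by their affine interpolants, and define $G$ using these. We keep $\ell$ constant inside the window, as in Proposition 6.

Inequality (20) remains valid, with its error replaced by its average over each window. The windows meeting $[t/2,t]$ have total length $O(t^{7/p}\lambda^2)$. The change in $E$ is therefore $\bar o(b/t)$, and (21) remains valid too. By Step 2, the interpolated deficit satisfies (25) at all times, and
$$\int_{t/2}^t|\dot D|\lesssim b^2.\tag{26}$$

Within one window, (21) and (22) show that $r/\lambda$, $\rho/\dot\lambda$ and $\Xi/\lambda$ change by $o(1)$. By (1) and (20), $0\le E(t_k^+)\le E(t_k^-)+o(b/t)$. So (B) holds at all times considered, with $3E_*$ and $2\delta_0$ in place of $2E_*$ and $\delta_0$.

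*Step 4: the center.* Integrating (22) with (3) gives $\Pi=o(\lambda/t)$, and then $\Xi=o(\lambda)$. By (19),
$$a-X=o(\lambda),\qquad\ell=(1+o(1))\,r.\tag{27}$$

*Step 5: the energy excess.* By (23) and (27), $0\le K\le G+o(b/t)$ at regular times. The windows occupy a vanishing fraction of time, and $K$ and $G$ are $O(b/t)$ on them. Thus
$$0\le K\le G+\bar o(b/t)$$
throughout. Differentiating $G$ with (20) and (21) gives
$$\dot G\le\frac{\dot D}2\Big(\frac1{\ell^2}-\frac1{r^2}\Big)+\frac JV(H-4G)+\bar o(b/t^2).$$
The first term is $\bar o(b/t^2)$, by (26) and (27). We also have $H\le4(1+\theta)K$ and $0<4J/V=2\rho/r\le4\nu/t$. Since $4\nu\theta=\nu-1$, it follows that
$$\dot G\le\frac{\nu-1}t\,G+\bar o(t^{2\nu-3}).$$
Multiply by $t^{1-\nu}$ and use (3). This gives $G\le o(t^{2\nu-2})=o(b/t)$. Consequently $G=o(b/t)$ at regular times, and $G$, $K$, $H$ are all $\bar o(b/t)$.

*Step 6: the scale.* Equations (21) and (25) now give
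$$\dot r=\rho+\bar o(\lambda/t),\qquad\dot\rho=\frac{4D_*}{\kappa r^3}+\bar o(\lambda/t^2).$$
In terms of $\xi_1=r/\lambda-1$ and $\xi_2=\rho/\dot\lambda-1$, these read
$$t\dot\xi_1=\nu(\xi_2-\xi_1)+\bar o(1),\qquad t\dot\xi_2=(\nu-1)\big((1+\xi_1)^{-3}-1-\xi_2\big)+\bar o(1).$$
Put $\Upsilon=3(\nu-1)\xi_1^2+\nu\xi_2^2$. If $\delta_0$ is small, then for some $c_\nu>0$,
$$t\dot\Upsilon=-2\nu(\nu-1)(3\xi_1^2+\xi_2^2)+O(|\xi|^3)+\bar o(1)\le-c_\nu\Upsilon+\bar o(1).$$
Multiplying by $t^{c_\nu-1}$ and using (3) gives $\Upsilon=o(1)$.

Together with Steps 2, 4 and 5, this shows that the sum in (B) is $o(1)$ and that $E=(1+o(1))E_*$ at regular times. The bootstrap is closed. ∎

## 7. Proofs of the theorems

We use a standard compactness fact [Ca]. A sequence of solutions that is bounded in $H^1$ on compact time intervals has a subsequence converging weakly in $H^1$ at each time. The limit is a weak $H^1$ solution. By uniqueness of such solutions, it is continuous in $H^1$ and conserves mass and energy.

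By Proposition 10,
$$u_n=e^{i\Theta}S+z_n,\qquad z_n=e^{i\Theta}w+Z .$$
Lemma 5(d) gives $\lambda\|Z\|_\infty=o(1)$ and $\|Z\|_2\lesssim\sum_{k\ge k_0}\eta_k$. For large $k_0$ we therefore have, uniformly in $n$,
$$\|z_n(t)\|_2\le\delta,\qquad\|z_n(t)\|_4=o(\lambda^{-1/2}).\tag{28}$$
At each fixed time, the parameters of $S$ lie in a compact set. So this decomposition, with its bounds, passes to weak limits.

**Proof of Theorem 2.** Take $\nu=\mu+1$. For $1/T\le\sigma\le1/\tau$, define the solutions
$$v_n(\sigma,x)=\sigma^{-1}e^{i|x|^2/4\sigma}\,\overline{u_n}(1/\sigma,\,x/\sigma).$$
This transformation preserves $\Omega$ and the mass. With $t=1/\sigma$,
$$E(v_n)=t^2E\big(e^{-i|x|^2/4t}u_n(t)\big),\qquad\|v_n(\sigma)\|_4^4=t^2\|u_n(t)\|_4^4.$$

We evaluate the energy at $t=\tau$. By (10), the bubble (24) and $Z$ have disjoint supports at that time. On the support of the bubble, $\Theta-|x|^2/4t=-|x-X|^2/4t$, so the bubble contributes $O(tb)$.

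A beam of generation $k$ is supported in $|x|\lesssim N_kt_k/\lambda_k$ at time $\tau$. Hence
$$\tau\|\nabla Z(\tau)\|_2+\|xZ(\tau)\|_2\lesssim\sum_k\frac{N_k\eta_kt_k}{\lambda_k}\lesssim\sum_kk^{13}\,t_k^{(\nu+1)/3}\lesssim1 .$$
Thus $E(v_n)\le C$.

Since $\|\nabla v_n\|_2^2=2E(v_n)+\frac12\|v_n\|_4^4$, the bounds (28) show that $v_n$ is bounded in $H^1$ on compact subintervals of $[1/T,\infty)$. Let $v$ be a limit solution. By (28) and Proposition 10, $\|v\|_2\le\|Q\|_2+\delta$ and
$$\|v(\sigma)\|_4^4=(2m+o(1))\,t^2\lambda^{-2}=(2m+o(1))\,\sigma^{2\mu}.$$
Conservation of $E(v)$ gives $\|\nabla v(\sigma)\|_2^2=(m+o(1))\sigma^{2\mu}$. A time translation finishes the proof. ∎

**Proof of Theorem 1.** Now $\nu>2$ and $p(\nu-2)\ge100$. By (C) and Lemma 5(d),
$$\|z_n(t)\|_{H^1}\lesssim\frac b\lambda+\sum_{k\ge k_0}\frac{N_k\eta_k}{\lambda_k}\lesssim T^{\nu-1}+\sum_{k\ge k_0}k^{13}\,t_k^{(\nu-2)/3}.$$
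The right side tends to zero as $k_0\to\infty$. Also, $e^{i\Theta}S$ and $e^{i(x_2/2-t/4)}S$ differ by a negligible error.

The $u_n$ are therefore bounded in $H^1$ on compact subintervals of $(0,T]$. For large $k_0$, a limit solution $u$ satisfies
$$\Big\|u(t)-\frac{e^{i\gamma(t)+ix_2/2}}{\ell(t)}\,Q\Big(\frac{x-a(t)}{\ell(t)}\Big)\Big\|_{H^1(\Omega)}\le\delta\qquad(0<t\le T),$$
with $\ell(t)=(1+o(1))t^\nu$ and $a(t)=(0,t)+o(t^\nu)$. In particular, $\|u\|_2\le\|Q\|_2+\delta$ and $\|\nabla u(t)\|_2=(\sqrt m+o(1))t^{-\nu}$.

The preceding proof bounds $\|(x+2it\nabla)u_n(t)\|_2=2\|\nabla v_n(1/t)\|_2$ uniformly in $n$, for each fixed $t$. Hence $xu(t)\in L^2$. The solution $\bar u(T-t)$ has all the stated properties. ∎
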